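\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sT}{\mathcal T}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\co}{\colon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\smin}{\smallsetminus}
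\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Pontryagin classes of cohomology manifolds]{On excision for self-dual sheaves and the Pontryagin classes of cohomology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove excision for the algebraic $K$-theory and $L$-theory of sheaves on euclidean neighborhood retracts, assuming only a local finiteness condition on the sheaves and inverting no primes. It follows that all integral cohomology manifolds have rational Pontryagin classes, and that the Hilbert--Smith conjecture holds for these spaces. Local contractibility and finite covering dimension are not required.
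\end{abstract}

\maketitle

\section{Introduction}

Novikov's theorem \cite{Novikov} says that the rational Pontryagin classes of a smooth manifold depend only on the underlying topological space. Ranicki and Weiss \cite{RW} traced this to one property of that space: each of its open subsets satisfies Poincar\'e duality. They turned this local duality into a cycle for an $L$-theory of cosheaves, proved an excision theorem, and recovered Hirzebruch's class from the resulting homology class.

\medskip
Their proof needs more than local duality. They define a category $\sC$ of cosheaves by natural finiteness conditions, but leave excision for it open. What they prove \cite[8.2]{RW} is excision for the subcategory $\sD$ generated by singular simplices. A compact euclidean neighborhood retract (ENR) gives a retract of an object of $\sD$, and the passage to retracts costs the prime $2$ \cite[8.3]{RW}. Spaces which have local Poincar\'e duality but are not ENRs are left out. In this paper we prove excision for the whole category, in its sheaf-theoretic form, and apply it to those spaces.

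\begin{defn}\label{defn-tame}
Let $R$ be a principal ideal domain. A bounded complex $F$ of sheaves of $R$-modules on $X$ is \emph{tame} if every neighborhood $U$ of every point contains a neighborhood $V$ of that point such that $H^*(U;F)\to H^*(V;F)$ has finitely generated image. We write $\sC_X$ for the derived category of tame complexes with compact support.
\end{defn}

The stalks of a tame complex need not be finitely generated. For the cosheaf $U\mapsto\Gamma_c(U;F)$, tameness and compact support become the two finiteness conditions of \cite[\S3]{RW}; see lemma~\ref{lem-perfect}. Our main result (theorems~\ref{thm-K} and~\ref{thm-L}) is that for every ENR $X$ the assembly maps
\[ X_+\wedge\bL^\bullet(R)\lra\bL^\bullet(\sC_X)~,\qquad X_+\wedge\bK(R)\lra\bK(\sC_X) \]
are homotopy equivalences, and likewise in quadratic $L$-theory.

\medskip
A \emph{cohomology manifold} is a space whose constant sheaf is tame and locally self-dual. Such a space need not be locally simply connected. Boundaries of hyperbolic Poincar\'e duality groups are well known examples \cite{BM}. The main result has two consequences for these spaces.
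\begin{itemize}
\item Every integral cohomology manifold has rational Pontryagin classes, which are the usual ones in the smooth case. For oriented spaces they are invariant under all proper maps with rationally acyclic fibers (theorem~\ref{thm-pont}). The case of a homeomorphism is Novikov's theorem.
\item A locally compact group which acts effectively on a connected integral cohomology manifold is a Lie group (theorem~\ref{thm-HS}).
\end{itemize}
Both depend on a further point. The leading term of the $\sL$-class of a cohomology manifold is a rational number, the \emph{index}, and we have to know that it is not zero. We show that it is a quotient of odd integers (theorem~\ref{thm-odd}).

\medskip
For ENR homology manifolds the index and the $\sL$-class are known from the work of Quinn \cite{Quinn} and Ranicki \cite[\S25]{Ran92}. For constructible self-dual sheaves, $\sL$-classes are due to Cappell and Shaneson \cite{CS}, and Woolf \cite{Woolf} showed that the Witt groups of such sheaves form a homology theory. Bartels and Nikolaus describe assembly in $K$-theory by means of a large category of completed cosheaves; see \cite{Harr}. Land and Volpe \cite{LV} give a recent sheaf-theoretic treatment of homology manifolds.

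The closest work after \cite{RW} is OpenAI's proof of the Hilbert--Smith conjecture for topological manifolds \cite{OpenAI}, which followed Pardon's proof in dimension three \cite{Pardon}. It uses the Witt groups of retracts of complexes built from continuous images of polyhedra, and determines them for spheres up to $2$-torsion of bounded exponent. The argument with characters in section~\ref{sec-padic} is taken from that paper. What we add to it is a signature for complexes with no polyhedral source, and the nonvanishing of the index. For cohomology manifolds the conjecture was known under metric hypotheses on the space and the action \cite{Mj}.

\medskip
Excision comes down to cutting a complex along the boundary of an open set. A complex built from simplices can be cut by subdivision. A general tame complex $F$ has nothing to subdivide, and extension by zero destroys tameness. Instead we alter $F\oplus F[1]$ outside a compact set $K$ so that it becomes constructible there. The scale of the alteration tends to zero near $K$, and this preserves tameness. A calculation of $K_0$ then removes the summand $F[1]$. The tool is a thickening by balls, as in \cite{KS2}, but with variable radius. Approximation by constructible sheaves at a uniform scale is studied in \cite{GV}. The use of $F\oplus F[1]$ and of an infinite swindle is familiar from \cite{Thomason} and \cite{PW}.

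\bigskip
\emph{Remark.} Spaces are locally compact, Hausdorff, second countable and of finite cohomological dimension over the coefficient ring. A \emph{complex} on a space is a bounded complex of sheaves, and all functors are derived. We use the standard sheaf operations as in \cite{KS} and \cite[Ch.~V]{BorelIC}. For locally closed $Z$, we write $F_Z$ for $F|_Z$ extended by zero. The notation $V\Subset U$ means that $V$ has compact closure in $U$, and \emph{near $K$} means on some open neighborhood of $K$.

\section{$K$-theory and $L$-theory: Generalities}

Our categories are stable $\infty$-categories, and subcategories are full and stable. A subcategory is \emph{thick} if it is closed under retracts, and \emph{dense} if every object is a retract of one of its objects. For thick $\sA\subset\sC$, the morphisms from $G$ to $F$ in the Verdier quotient $\sC/\sA$ are the filtered colimit of the morphisms $G'\to F$, indexed by the $G'\to G$ with cone in $\sA$.

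\medskip
We use the following facts about nonconnective $K$-theory \cite{BGT,Schlichting}. The functor $\bK$ commutes with filtered colimits, is additive on cofiber sequences of exact functors, and takes dense inclusions to homotopy equivalences. The sequence $\bK(\sA)\to\bK(\sC)\to\bK(\sC/\sA)$ is a cofiber sequence. The group $\pi_0\bK(\sC)$ is the Grothendieck group of the idempotent completion of $\sC$. The spectrum $\bK(R)$ of perfect complexes over a principal ideal domain is connective. Finally, a dense inclusion which is onto on Grothendieck groups is an equivalence \cite[Thm.~2.1]{Thomason}.

\medskip
Suppose that $\sC$ has a symmetric bilinear functor $\beta(F,G)\simeq\map(F,DG)$, where $F\to DDF$ is always an isomorphism. An \emph{$n$-dimensional form} on $F$ is an $n$-cycle in $\beta(F,F)^{h\ZZ/2}$. It is \emph{Poincar\'e} if its adjoint $F\to DF[-n]$ is an isomorphism. A \emph{lagrangian} is a morphism $L\to F$, with a nullhomotopy of the restricted form, such that $L\to F\to DL[-n]$ is a cofiber sequence. Poincar\'e objects modulo those with a lagrangian form the group $L^n(\sC)=\pi_n\bL^\bullet(\sC)$. Homotopy orbits in place of homotopy fixed points give the quadratic theory $\bL_\bullet(\sC)$. Both commute with filtered colimits.

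Let $\sA\subset\sC$ be thick and closed under $D$. Define forms on an object $G$ of $\sC/\sA$ by taking the colimit of the forms on $G'$, over the $G'\to G$ with cone in $\sA$. The localization theorem says that
\[ \bL^\bullet(\sA)\lra\bL^\bullet(\sC)\lra\bL^\bullet(\sC/\sA) \]
is a cofiber sequence, and similarly for $\bL_\bullet$. We fix signs so that the connecting homomorphism takes a Poincar\'e pair with boundary in $\sA$ to that boundary. For all this see \cite{CDH1} and \cite[\S1.1, \S4.4]{CDH2}.

\begin{expl}\label{expl-L}
For perfect complexes over $R$ we obtain the $4$-periodic spectrum $\bL^\bullet(R)$. For $n\equiv0,1,2,3$ mod $4$ the groups $L^n(\ZZ)$ are $\ZZ,\ZZ/2,0,0$, and the groups $L^n(\RR)$ are $\ZZ,0,0,0$. In both cases $L^{4j}$ is identified with $\ZZ$ by the signature. The localization of $\bL^\bullet(\ZZ)$ at $2$ is a wedge of Eilenberg--MacLane spectra \cite{TW,HLN}.
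\end{expl}

\begin{lem}\label{lem-assembly}
Let $E$ be a functor from ENRs to spectra with $E(\emptyset)\simeq0$. Suppose that
\begin{itemize}
\item[(a)] the two end inclusions $X\to X\times[0,1]$ induce the same map on $\pi_*E$;
\item[(b)] for open $U,V$ covering $X$, the square formed by $E(U\cap V)$, $E(U)$, $E(V)$ and $E(X)$ is homotopy cocartesian;
\item[(c)] $E$ takes increasing unions of open sets to homotopy colimits.
\end{itemize}
Then there is a natural homotopy equivalence $X_+\wedge E(\pt)\to E(X)$.
\end{lem}

\proof By (a) we have the assembly map of \cite{WW},
\[ X_+\wedge E(\pt)\simeq\hocolim_{\Delta^k\to X}E(\Delta^k)\lra E(X)~. \]
It is an equivalence for convex open sets in $\RR^d$ by (a). It is then one for finite unions of these by (b) and induction, for all open sets in $\RR^d$ by (c), and for their retracts by naturality. \qed

\section{Tame complexes and their duals}

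For a complex $F$ and a point $x$, let $\sH_x(F)$ be the graded ind-module formed by the $H^*(U;F)$, where $U$ runs through the neighborhoods of $x$. This is a cohomological functor of $F$ with values in an abelian category. Tameness at $x$ depends only on the isomorphism class of $\sH_x(F)$. We will use an elementary fact about modules over a noetherian ring.
\begin{itemize}
\item[$(*)$] Take a commutative diagram with three exact rows $M'_i\to M_i\to M''_i$, for $i=0,1,2$, and maps from each row to the next. If $M''_0\to M''_1$ and $M'_1\to M'_2$ have finitely generated image, then so has $M_0\to M_2$.
\end{itemize}
It shows that the tame complexes form a thick subcategory. The next lemma is the usual argument for Wilder's finiteness theorem \cite[II.17]{Bredon}.

\begin{lem}\label{lem-perfect}
Let $F$ be tame. For compact sets $A,B$ with $A\subset\inter B$, and for open sets $V\Subset U$, the maps
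\[ \Gamma(B;F)\lra\Gamma(A;F)~,\qquad\Gamma_c(V;F)\lra\Gamma_c(U;F) \]
factor through perfect complexes. The cohomology of these can be confined to a range of degrees depending only on $F$.
\end{lem}

\proof We first show by induction on $i$ that $H^i(B;F)\to H^i(A;F)$ always has finitely generated image. The induction starts because $F$ is bounded. Fix $B$. Call a compact set in $\inter B$ \emph{good} if it has a compact neighborhood $A'\subset B$ such that $H^i(B;F)\to H^i(A';F)$ has finitely generated image. Each point of $\inter B$ has a good neighborhood. Let $A_1,A_2$ be good, with neighborhoods $A'_1,A'_2$ as above, and choose compact neighborhoods $A''_k\subset\inter A'_k$ of $A_k$. Apply $(*)$ to the Mayer--Vietoris sequences of $(B,B)$, $(A'_1,A'_2)$ and $(A''_1,A''_2)$, using the inductive hypothesis for $A''_1\cap A''_2\subset\inter(A'_1\cap A'_2)$. This shows that $A_1\cup A_2$ is good. So all compact sets in $\inter B$ are good.

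Next choose $V=V_0\Subset V_1\Subset V_2\subset U$ and compact sets $B_k\supset V_2$ with $B_{k+1}\subset\inter B_k$. Apply $(*)$ to the sequences
\[ H^{i-1}(B_k\smin V_k;F)\lra H^i_c(V_k;F)\lra H^i(B_k;F)\qquad(k=0,1,2). \]
It follows that $H^i_c(V;F)\to H^i_c(U;F)$ has finitely generated image.

By inserting an intermediate set, we can write either of our two maps as a composite $\psi\varphi$ of maps which have finitely generated image in cohomology. A complex over $R$ splits as the sum of its shifted cohomology modules. Accordingly $\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ is the map on cohomology and $\varphi_1$ consists of classes in $\operatorname{Ext}^1$, and similarly for $\psi$. As $\operatorname{Ext}^2=0$, we have $\psi\varphi=\psi_0\varphi+\psi_1\varphi_0$. This factors through $\operatorname{im}\psi_0\oplus\operatorname{im}\varphi_0$. \qed

\medskip
Conversely, the factorization property for compact sets implies tameness. By base change and the K\"unneth formula, tameness is therefore preserved by proper direct images, external products $\boxtimes$, and extension of scalars to another principal ideal domain $R'$. On an open subset of $\RR^d$, \emph{constructible} will mean $\RR$-constructible as in \cite[\S8.4]{KS}. Constructible complexes form a thick subcategory and are tame. They are preserved by analytic inverse images, by analytic direct images which are proper on the support, and by $F\mapsto F_Z$ for locally closed subanalytic $Z$.

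Let $\omega_X$ be the dualizing complex and put $DF=\mathcal Hom(F,\omega_X)$.

\begin{lem}\label{lem-dual}
If $F$ is tame, then $DF$ is tame, and the canonical maps $F\to DDF$ and $DF\otimes_RR'\to D(F\otimes_RR')$ are isomorphisms.
\end{lem}

\proof Write $\vee$ for the derived $R$-dual. For open $U$ and compact $A$, Verdier duality gives
\[ \Gamma(U;DF)=\Gamma_c(U;F)^\vee~,\qquad\Gamma_A(X;DF)=\Gamma(A;F)^\vee~. \]
The first formula and lemma~\ref{lem-perfect} show that $DF$ is bounded and tame. As $U$ and $A$ run through the neighborhoods of $x$, the inverse systems $\Gamma_c(U;DF)$ and $\Gamma_A(X;DF)$ are interleaved. So on stalks at $x$ our two maps are the colimits of
\[ \Gamma(A;F)\to\Gamma(A;F)^{\vee\vee}~,\qquad\Gamma_c(U;F)^\vee\otimes_RR'\to\operatorname{Hom}_R(\Gamma_c(U;F),R')~. \]
These come from natural transformations which are isomorphisms on perfect complexes. By lemma~\ref{lem-perfect} the colimits are isomorphisms. \qed

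\begin{defn}
Put $\beta(F,G)=\map(F\otimes G,\omega_X)=\Gamma_c(X;F\otimes G)^\vee$. A \emph{self-dual complex} of dimension $n$ on $X$ is a tame complex, with arbitrary support, equipped with an $n$-dimensional Poincar\'e form.
\end{defn}

For any map $f\co X\to X'$, the cup product $f_!F\otimes f_!G\to f_!(F\otimes G)$ carries forms on $F$ to forms on $f_!F$. Over an open set where $f$ is proper on $\supp F$, this preserves self-duality, because $f_*D=Df_!$. On compactly supported complexes $f_!=f_*$, and the cup product is the lax symmetric monoidal structure of $f_*$. Thus $X\mapsto\sC_X$ is a functor from spaces to categories with duality. These categories are essentially small, since the stalks of a tame complex are countably generated. The category $\sC_\pt$ consists of the perfect complexes. For open $U\subset X$ we regard $\sC_U$ as the thick subcategory of $\sC_X$ of complexes supported in $U$.

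\begin{expl}\label{expl-cm}
An \emph{$n$-dimensional cohomology manifold} over $R$ is a space $X$ such that $R_X$ is tame and $\omega_X$ is locally isomorphic to $R_X[n]$. We speak of integral and rational cohomology manifolds when $R=\ZZ$ and $R=\QQ$. An orientation $R_X[n]\cong\omega_X$, composed with the multiplication, makes $R_X$ a self-dual complex of dimension $n$. By lemma~\ref{lem-dual}, all this survives extension of scalars.

These are the classical cohomology manifolds of Wilder and Borel; see \cite[Ch.~I]{Borel} and \cite[V.16]{Bredon} for the following facts. The space $X$ is locally connected and has cohomological dimension $n$. If it is connected and oriented, then evaluation on the fundamental class $[X]$ is an isomorphism $H^n_c(X;R)\to R$. In that case $H^n_c(V;R)\to H^n_c(X;R)$ is onto for every nonempty open $V$, and $H^n_c(Z;R)=0$ for every closed $Z\ne X$.
\end{expl}

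\section{Cutting a tame complex}

\begin{prop}\label{prop-cut}
Let $F$ be a tame complex on an open set $O\subset\RR^d$, let $K\subset O$ be compact, and let $\varepsilon>0$. There exist $G$ in $\sC_O$, supported within distance $3\varepsilon$ of $\supp F$, and a morphism $G\to F\oplus F[1]$ which is an isomorphism on the stalks at all points of $K$.
\end{prop}

The proof needs two lemmas. After enlarging $K$ and shrinking $O$, we may assume that they are finite unions of closed and of open cubes, respectively. Put
\[ W=O\smin K~,\qquad\rho(x)=\min\big(\varepsilon,\tfrac12\operatorname{dist}(x,\RR^d\smin W)\big). \]
The function $\rho$ is semialgebraic and $1$-Lipschitz, and it is positive exactly on $W$. For $0\le t\le1$ let
\[ Z_t=\{(x,y)\in O\times O~:~|x-y|\le t\rho(x)\}~, \]
with projections $p(x,y)=x$ and $q(x,y)=y$. The map $p$ is proper. For a complex $E$ on $O$ define $\Phi_tE=p_*q^*E$, using $Z_t$. Restriction gives natural maps $\Phi_tE\to\Phi_sE$ for $s\le t$, and $\Phi_0E=E$. We write $\Phi=\Phi_1$ and
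\[ \iota\co\Phi E\lra E~. \]
The support of $\Phi E$ is within $\varepsilon$ of that of $E$. Since $p^{-1}(W)\subset W\times W$, the complex $\Phi E$ is constructible on $W$ whenever $E$ is.

\begin{lem}\label{lem-ind}
For every complex $E$ on $O$ and every $x\in K$, the map $\iota$ induces an isomorphism $\sH_x(\Phi E)\to\sH_x(E)$.
\end{lem}

\proof Let $N_r$ be the open ball of small radius $r$ about $x$. As $\rho(x)=0$, the map $q$ takes $p^{-1}N_r\subset Z_1$ into $N_{2r}$. So it induces
\[ \kappa\co H^*(N_{2r};E)\lra H^*(p^{-1}N_r;q^*E)=H^*(N_r;\Phi E)~. \]
The composite $\iota\kappa$ is the restriction map. The composite $\kappa\iota$ is induced by the map $p^{-1}N_r\to p^{-1}N_{2r}$ which takes $(z,y)$ to $(y,y)$. Put $z_s=z+s(y-z)$ for $0\le s\le1$. Then $z_s\in N_{2r}$ and
\[ |z_s-y|=|z-y|-|z_s-z|\le\rho(z)-|z_s-z|\le\rho(z_s)~. \]
So $(z_s,y)$ is a homotopy from the inclusion to that map, and it commutes with $q$. By homotopy invariance \cite[2.7.5]{KS}, $\kappa\iota$ is also the restriction map. \qed

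\begin{lem}\label{lem-factor}
Over $W$, the morphism $\iota\co\Phi F\to F$ factors through a constructible complex.
\end{lem}

\proof Put $t_k=k/(d+1)$ and $E_k=(\Phi_{t_k}F)|_W$, so that $\iota$ is the composite $E_{d+1}\to E_d\to\cdots\to E_0$. Choose a locally finite linear triangulation of $W$ which is fine enough for the following. For each open simplex $\sigma$ and each $k\le d$ there are compact balls $A\subset\inter B$ such that, for all $x\in\sigma$,
\[ \{y:|x-y|\le t_k\rho(x)\}\subset A~,\qquad B\subset\{y:|x-y|\le t_{k+1}\rho(x)\}~. \]
This is possible because $\rho$ is continuous and positive on $W$. By proper base change, $E_{k+1}\to E_k$ factors over $\sigma$ through the map of constant complexes $\Gamma(B;F)\to\Gamma(A;F)$. By lemma~\ref{lem-perfect} it factors over $\sigma$ through a constant perfect complex, in a fixed range of degrees. Let $S_m$ be the union of the open $m$-simplices. Summing over these simplices, we find that
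\begin{equation}\label{eq-strata}
(E_{k+1})_{S_m}\lra(E_k)_{S_m}
\end{equation}
factors through a constructible complex.

Now work in the Verdier quotient of all complexes on $W$ by the constructible ones. A morphism becomes zero there if and only if it factors through a constructible complex. Let $W_m$ be the open set $\bigcup_{i\ge m}S_i$. We claim that in the quotient $E_{d+1}\to E_{d+1-m}$ lifts to $(E_{d+1-m})_{W_m}$. For $m=0$ this is trivial. Given a lift for $m$, compose it with the map to $(E_{d-m})_{W_m}$. The further composite to $(E_{d-m})_{S_m}$ factors through \eqref{eq-strata}, and so vanishes. Hence there is a lift to $(E_{d-m})_{W_{m+1}}$. Since $W_{d+1}$ is empty, $E_{d+1}\to E_0$ is zero in the quotient. \qed

\proof[Proof of proposition~\ref{prop-cut}]
Let $j\co W\to O$ be the inclusion and take a factorization $j^*\Phi F\to C_0\to j^*F$ as in lemma~\ref{lem-factor}. Choose a finite union of open cubes $T$ which contains $\supp\Phi F$ and $\supp F$ and lies within $2\varepsilon$ of $\supp F$. Applying $(-)_T$ to the factorization, we may assume that $C_0$ is supported within $2\varepsilon$ of $\supp F$. Let $C$ be the homotopy pushout of
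\[ j_!C_0\longleftarrow j_!j^*\Phi F\lra\Phi F~. \]
Then $C$ is constructible on $W$, and there are morphisms $s\co\Phi F\to C$ and $\pi\co C\to F$ with $\pi s=\iota_F$. Put
\[ e=s\circ\Phi(\pi)\co\Phi C\to C~,\qquad G_0=\operatorname{cone}(\iota_C-e\co\Phi C\to C)~. \]
The complex $G_0$ is constructible on $W$ and is supported within $3\varepsilon$ of $\supp F$. By naturality of $\iota$,
\[ \pi(\iota_C-e)=\pi\iota_C-\iota_F\Phi(\pi)=0~. \]
So $\pi$ extends to a morphism $a\co G_0\to F$. Let $b$ be the composite of $G_0\to\Phi C[1]$ with $(\pi\iota_C)[1]\co\Phi C[1]\to F[1]$.

Fix $x\in K$, apply $\sH_x$, and use lemma~\ref{lem-ind} to identify $\sH_x\Phi$ with $\sH_x$. Then $\pi s$ becomes the identity and $e$ becomes the idempotent $s\pi$ of $\sH_x(C)$. Hence $\pi$ maps both the kernel and the cokernel of $1-e$ isomorphically to $\sH_x(F)$. In the exact sequence
\[ 0\lra\operatorname{coker}(1-e)\lra\sH_x(G_0)\lra\ker(1-e)[1]\lra0~, \]
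the map $a$ restricts to an isomorphism on the left-hand term. The map $b$ vanishes on that term and induces an isomorphism on the right-hand term. Therefore
\[ (a,b)\co\sH_x(G_0)\lra\sH_x(F\oplus F[1]) \]
is an isomorphism. It follows that $G_0$ is tame at $x$, and that $(a,b)$ is an isomorphism on stalks at $x$.

Finally choose a finite union of open cubes $V$ with $K\subset V\Subset O$, and put $G=(G_0)_V$. This agrees with $G_0$ near $K$ and is constructible on $W$. So it is tame everywhere, and $G\to G_0\to F\oplus F[1]$ is the required morphism. \qed

\medskip
Now let $X$ be an ENR, and let $K\subset U\subset X$ with $K$ closed and $U$ open. Let $\sT$ be the category of compactly supported complexes on $X$ which are tame near $K$. Let $\sN\subset\sT$ be the thick subcategory of those which vanish near $K$.

\begin{cor}\label{cor-cut}
For $F$ in $\sT$ there exist $G$ in $\sC_U$ and a morphism $G\to F\oplus F[1]$ which is an isomorphism near $K$.
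\end{cor}

\proof Shrink $U$ so that $F$ is tame on $U$, and choose a closed neighborhood $N\subset U$ of $K$. Embed $X$ as a closed subset of $\RR^d$, with a retraction $r$ from an open neighborhood, and extend $F$ by zero. Choose $\varepsilon$ so that the closed $3\varepsilon$-neighborhood $Z$ of $\supp F$ lies in the domain of $r$. Apply proposition~\ref{prop-cut} to the compact set $Z\cap r^{-1}(N)$ in the open set $r^{-1}(U)$. The resulting $G'\to F\oplus F[1]$ is an isomorphism on all of $r^{-1}(N)$, as both sides vanish outside $Z$. Take $G=r_!G'$. \qed

\begin{cor}\label{cor-cofinal}
Let $G$ be in $\sC_U$. Among the morphisms $G'\to G$ in $\sT$ with cone in $\sN$, those with $G'$ in $\sC_U$ are cofinal. The functor
\begin{equation}\label{eq-germ}
\sC_U/\sC_{U\smin K}\lra\sT/\sN
\end{equation}
is fully faithful and has dense image.
\end{cor}

\proof For cofinality it suffices to factor each morphism from $G$ to an object $E$ of $\sN$ through an object of $\sC_{U\smin K}$. The morphism factors through $G\to G_A$, where $A=\supp G\cap\supp E$ is a compact subset of $U\smin K$. Apply corollary~\ref{cor-cut} to $DG$ and the pair $A\subset U\smin K$, and dualize. We get $T$ in $\sC_{U\smin K}$ and a morphism $G\oplus G[-1]\to T$ which is an isomorphism near $A$. Then $G\to G_A$ factors as
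\[ G\lra T\lra T_A\cong G_A\oplus G_A[-1]\lra G_A~. \]
Cofinality implies that \eqref{eq-germ} is fully faithful. Density is corollary~\ref{cor-cut}. \qed

\section{Excision}

Write $I=[0,1]$.

\begin{lem}\label{lem-homotopy}
The functors $X\mapsto\bK(\sC_X)$, $\bL^\bullet(\sC_X)$ and $\bL_\bullet(\sC_X)$ satisfy conditions \textup{(a)} and \textup{(c)} of lemma~\ref{lem-assembly}.
\end{lem}

\proof Condition (c) holds because supports are compact. For (a) in $L$-theory, let $F$ be a Poincar\'e object of $\sC_X$. Its product with the symmetric Poincar\'e pair $R_I\to R_{\{0\}}\oplus R_{\{1\}}$ is a bordism between the two images of $F$. Nondegeneracy is the formula $D(F\boxtimes R_I)\cong DF\boxtimes R_{(0,1)}[1]$.

For $K$-theory, additivity shows that the map on $K$-groups induced by $F\mapsto F\boxtimes E$ depends only on the class of $E$ in $K_0(\sC_I)$. So we need $[R_{\{0\}}]=[R_{\{1\}}]$. We have
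\[ [R_{[0,1)}]+[R_{\{1\}}]=[R_I]=[R_{(0,1]}]+[R_{\{0\}}]~, \]
and by symmetry it is enough to show $[R_{[0,1)}]=0$. Let $S$ be the direct sum of the sheaves $R_{[a,b)}$ over all dyadic intervals $[a,b)=[i2^{-k},(i+1)2^{-k})$ in $I$, where $k\ge0$.

We check that $S$ is tame. For a compact interval $J\subset I$, cohomology commutes with direct sums. The group $H^*(J;R_{[a,b)})$ is $R$ in degree $0$ if $[a,b)$ contains the right endpoint of $J$, and is zero otherwise. Let $J'$ be a compact interval in the interior of $J$ relative to $I$. The right endpoints of $J$ and $J'$ are distinct or both equal to $1$, so only finitely many of the $[a,b)$ contain both. Hence $H^*(J;S)\to H^*(J';S)$ has finitely generated image.

Let $m$ be the midpoint of $[a,b)$. The sum of the exact sequences
\[ 0\lra R_{[a,m)}\lra R_{[a,b)}\lra R_{[m,b)}\lra0 \]
is an exact sequence $0\to S'\to S\to S''\to0$. On the other hand $S\cong R_{[0,1)}\oplus S'\oplus S''$. So $S'$ and $S''$ are tame, and $[R_{[0,1)}]=0$. \qed

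\begin{thm}\label{thm-K}
For every ENR $X$, the assembly map $X_+\wedge\bK(R)\to\bK(\sC_X)$ is a homotopy equivalence. In particular $\pi_{-1}\bK(\sC_X)=0$.
\end{thm}

\proof It remains to check condition (b). Let $X=U\cup V$ and $K=X\smin V$. Corollary~\ref{cor-cofinal}, applied to $U$ and to $X$, shows that
\begin{equation}\label{eq-exc}
\sC_U/\sC_{U\cap V}\lra\sC_X/\sC_V
\end{equation}
is fully faithful with dense image. So it induces a homotopy equivalence in $K$-theory, and (b) follows from the localization sequences. \qed

\begin{thm}\label{thm-cut}
The functor \eqref{eq-germ} is an equivalence. For every $F$ in $\sT$ there exist $G$ in $\sC_U$ and a morphism $G\to F$ which is an isomorphism near $K$.
\end{thm}

\proof Since $U\smin K$ is an ENR, $\pi_{-1}\bK(\sC_{U\smin K})=0$. So $K_0(\sC_U)$ maps onto the Grothendieck group of the idempotent completion of $\sC_U/\sC_{U\smin K}$. By Thomason's theorem this quotient is idempotent complete. A fully faithful functor with dense image and idempotent complete source is an equivalence.

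Thus $F$ is isomorphic in $\sT/\sN$ to some $G_1$ in $\sC_U$. By corollary~\ref{cor-cofinal}, the isomorphism is represented by a diagram $G_1\leftarrow G\to F$ with $G$ in $\sC_U$. The cone of $G\to F$ is zero in $\sT/\sN$, so it lies in $\sN$. \qed

\begin{thm}\label{thm-L}
For every ENR $X$ and every principal ideal domain $R$, the assembly maps
\[ X_+\wedge\bL^\bullet(R)\lra\bL^\bullet(\sC_X)~,\qquad X_+\wedge\bL_\bullet(R)\lra\bL_\bullet(\sC_X) \]
are homotopy equivalences. For open $V\subset X$ there is a natural isomorphism
\[ L^n(\sC_X/\sC_V)\cong H_n(X,V;\bL^\bullet(R))~. \]
\end{thm}

\proof By theorem~\ref{thm-cut}, the functor \eqref{eq-exc} is an equivalence. The forms on an object $G$ of its source, and on the image of $G$, are colimits over two systems of morphisms $G'\to G$. By corollary~\ref{cor-cofinal} the first system is cofinal in the second. So \eqref{eq-exc} is also an equivalence on forms, symmetric or quadratic. Condition (b) of lemma~\ref{lem-assembly} now follows from the localization theorem, and so does the last statement. \qed

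\begin{rem}
For a closed oriented topological $n$-manifold $M$, the sheaf $\ZZ_M$ is a Poincar\'e object of $\sC_M$. So it determines an element of $H_n(M;\bL^\bullet(\ZZ))$. To obtain such an element without inverting $2$, the method of \cite[\S8]{RW} needs topological handle decompositions.
\end{rem}

\section{The $\sL$-class of a self-dual complex}

Let $Y$ be any space, with one-point compactification $Y^+$. A \emph{probe} is a pointed map $f\co Y^+\to P$ to a compact pointed polyhedron. We use the continuity of sheaf cohomology in the following form. Every class in $H^k_c(Y;A)=\tilde H^k(Y^+;A)$, for an abelian group $A$, is $f^*u$ for some probe $f$. If $f^*u=0$, then $f=gf'$ for a probe $f'$ and a pointed map $g$ with $g^*u=0$.

Let $F$ be a self-dual complex of dimension $n$ on $Y$, and let $f$ be a probe. The map $Y\to P$ is proper away from the base point $*$, so $f_!F$ is self-dual there. Choose a contractible open neighborhood $N$ of $*$ and put $K=P\smin N$. By theorem~\ref{thm-cut} there is a morphism $G\to f_!F$, with $G$ in $\sC_P$, which is an isomorphism near $K$. The form pulled back to $G$ is Poincar\'e near $K$, so it is Poincar\'e in $\sC_P/\sC_N$.

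\begin{defn}
We write $\sigma_f(F)$ for the class of $G$ in
\[ L^n(\sC_P/\sC_N)\cong\tilde H_n(P;\bL^\bullet(R))~. \]
\end{defn}

Any two choices of $G$ receive a map from a third, which we obtain by applying theorem~\ref{thm-cut} to their homotopy pullback over $f_!F$. So the class does not depend on $G$. It does not depend on $N$, because a $G$ which serves for one $N$ serves for any larger one. As $G$ can be chosen with support in $P\smin*$, only the restriction of $f_!F$ and its form to $P\smin*$ matters. The class is additive in $F$ and compatible with extension of scalars. For a pointed map $g\co P\to P'$ we have
\begin{equation}\label{eq-nat}
\sigma_{gf}(F)=g_*\sigma_f(F)~,
\end{equation}
since $g_!G$ serves for $gf$ as soon as $g(N)\subset N'$.

\medskip
Now take $R=\RR$. A map of spectra with rational target is determined by its effect on homotopy groups, and that effect can be prescribed. So there is a unique transformation of homology theories
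\[ \ch=(\ch_k)\co H_n(-;\bL^\bullet(\RR))\lra\bigoplus_{k\equiv n\ (4)}H_k(-;\QQ) \]
which is the signature on a point.

\begin{defn}
For $k\equiv n$ mod $4$, the linear map $\sL_k(F)\co H^k_c(Y;\QQ)\to\QQ$ is given by
\[ \langle f^*u,\sL_k(F)\rangle=\langle u,\ch_k\sigma_f(F)\rangle~. \]
\end{defn}

This is well defined and linear, by \eqref{eq-nat} and continuity; two probes can be compared in the product of their targets. We write $\sL(F)$ for the total class.

\begin{prop}\label{prop-L}
The class $\sL(F)$ has the following properties.
\begin{itemize}
\item[(i)] It is invariant under isometries and additive for orthogonal sums.
\item[(ii)] It commutes with restriction to open sets and with proper direct images.
\item[(iii)] Given $n$ and $u\in H^k_c(Y;\QQ)$, there is an integer $m>0$ such that $m\langle u,\sL_k(F)\rangle\in\ZZ$ for all self-dual $F$ of dimension $n$. If $u$ is pulled back from the integral generator by a probe $Y^+\to S^k$, we can take $m=1$.
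\item[(iv)] For a smooth oriented manifold $M$, the class $\sL(\RR_M)$ is Poincar\'e dual to Hirzebruch's class $\sL(TM)$.
\end{itemize}
\end{prop}

\proof Part (i) is clear. For (ii), compose probes with the collapse map $Y^+\to V^+$ of an open set $V$, or with the map of compactifications induced by a proper map. Over $P\smin*$, the direct images to be compared are the same.

For (iii), choose a probe which represents $u$. The group $\tilde H_n(P;\bL^\bullet(\RR))$ is finitely generated, so any homomorphism from it to $\QQ$ has bounded denominators. For $P=S^k$ the homomorphism in question is the signature on $L^{n-k}(\RR)$.

For (iv), let $M_0$ be a compact smooth oriented $n$-manifold, and let $g\co(M_0,\partial M_0)\to(X,V)$ be a map to an ENR $X$ with open subset $V$. Then $g_!\RR_{\inter M_0}$ is a Poincar\'e object of $\sC_X/\sC_V$. By Poincar\'e--Lefschetz duality, bordisms give algebraic bordisms and boundaries give algebraic boundaries. So we have a transformation of homology theories $\theta$ from oriented bordism to $H_*(-;\bL^\bullet(\RR))$. On a point, $\ch\circ\,\theta$ agrees with the transformation
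\[ (M_0,g)\mapsto g_*\big(\sL(TM_0)\cap[M_0,\partial M_0]\big) \]
by the signature theorem. As the target is rational, the two agree everywhere. Given a probe $f$ on $M$, choose a compact codimension zero submanifold $M_0$ whose interior contains $f^{-1}(P\smin N)$. Then $f_!\RR_{\inter M_0}$ can serve as $G$ in the definition of $\sigma_f(\RR_M)$, and (iv) follows. \qed

\section{The index of a cohomology manifold}

\begin{defn}
Let $X$ be a connected oriented rational cohomology manifold of dimension $n\ge1$. Put $\sL(X)=\sL(\RR_X)$. The \emph{index} of $X$ is the rational number determined by
\[ \sL_n(X)=\ind(X)\cdot[X]~. \]
\end{defn}

The index does not depend on the orientation. By proposition~\ref{prop-L} it is unchanged by passage to a nonempty connected open subset, and it is $1$ for manifolds. To show that it is nonzero for integral cohomology manifolds, we make a local version of the proof that the signature of a manifold is congruent to the square of the middle Wu class.

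\begin{lem}\label{lem-wu}
There is a homomorphism
\[ w\co\tilde H_n(P;\bL^\bullet(\ZZ))\lra\tilde H_n(P;\FF_2)~, \]
natural in the compact pointed polyhedron $P$, such that $w(\sigma_f(\ZZ_X))=f_*[X]$ for every probe $f$ on an oriented integral cohomology manifold $X$ of dimension $n$.
\end{lem}

\proof First let $E$ be a self-dual complex of dimension $n$ over $\FF_2$ on a space $U$. Its form $\varphi$ gives a map
\[ \big(\Gamma_c(U;E)\otimes\Gamma_c(U;E)\big)_{h\ZZ/2}\lra\FF_2[-n]~. \]
Pulling this back along a class $x\co\FF_2[-n]\to\Gamma_c(U;E)$, we get an element
\[ Q(x)\in H^n(B\ZZ/2;\FF_2)=\FF_2~. \]
In cochain terms, $Q(x)$ is the evaluation of $x\cup_nx$. The function $Q$ is additive, since the cross term in $Q(x+y)$ is a transfer from the trivial group, and these transfers vanish. By self-duality $H^0(U;E)$ is the dual vector space of $H^n_c(U;E)$. So $Q$ is the pairing with a unique $v\in H^0(U;E)$. Put
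\[ w(E)=\varphi(v,v)\in H^{-n}(U;\omega_U)=\operatorname{Hom}(H^n_c(U;\FF_2),\FF_2)~. \]
The function $Q$ is compatible with extension by zero from open sets, and it is unchanged by proper direct images. Hence $w$ commutes with restriction to open sets and with proper direct images. It is additive for orthogonal sums.

Suppose that $L\to E$ is a lagrangian. Then $Q$ vanishes on the image of $H^n_c(U;L)$, which means that $v$ maps to zero in $H^0(U;DL[-n])$. So $v$ lifts to $H^0(U;L)$, and $w(E)=0$. Suppose instead that $E$ is the constant sheaf on $X$. Then
\[ Q(x)=\langle Sq^0x,[X]\rangle=\langle x,[X]\rangle~, \]
so that $v=1$ and $w(E)=[X]$.

Now take a Poincar\'e object of $\sC_P/\sC_N$ over $\ZZ$. It is represented by a form in $\sC_P$ which is Poincar\'e on some open $U\supset P\smin N$. Reduce it mod $2$, using lemma~\ref{lem-dual}, and compose $w$ of the result with $H^n(P,N;\FF_2)\to H^n_c(U;\FF_2)$. This gives an element of $\tilde H_n(P;\FF_2)$. Isometries and lagrangians in $\sC_P/\sC_N$ restrict to isometries and lagrangians over a small enough $U$. We therefore get a homomorphism on $L^n(\sC_P/\sC_N)$, and it has the stated properties. \qed

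\begin{thm}\label{thm-odd}
The index of a connected oriented integral cohomology manifold $X$ is a quotient of odd integers. If $X$ has finite covering dimension, it is an odd integer.
\end{thm}

\proof Choose a probe $f\co X^+\to P$ and $u\in\tilde H^n(P;\ZZ)$ with $\langle f^*u,[X]\rangle=1$, and put $a=\sigma_f(\ZZ_X)$. We triangulate $P$ with $*$ as a vertex. By example~\ref{expl-L}, the localization of $a$ at $2$ has components
\[ a_k\in\tilde H_k(P;L^{n-k}(\ZZ)\otimes\ZZ_{(2)})~, \]
and these are natural in the probe. Let $k>n$. Then $H^k_c(X;\ZZ/2^r)=0$ for all $r$. By continuity and \eqref{eq-nat}, the reduction of $a_k$ mod $2^r$ pairs trivially with $\tilde H^k(P;\ZZ/2^r)$. (When the coefficient group is $\ZZ/2$, take $r=1$.) The pairing between homology and cohomology over $\ZZ/2^r$ is perfect, so these reductions vanish. As $a_k$ lies in a finitely generated $\ZZ_{(2)}$-module, $a_k=0$.

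Let $i\co P^{(n)}\to P$ be the inclusion of the $n$-skeleton. It is onto on homology in degrees $\le n$ with any coefficients. Hence $ma=i_*b$ for some odd integer $m$ and some $b\in\tilde H_n(P^{(n)};\bL^\bullet(\ZZ))$. By Hopf's theorem there is a pointed map $g\co P^{(n)}\to S^n$ with $g^*s=i^*u$, where $s$ is the generator. Extension of scalars to $\RR$, followed by $\langle s,\ch_n(-)\rangle$, is an isomorphism
\[ \tilde H_n(S^n;\bL^\bullet(\ZZ))\cong L^0(\ZZ)\cong\ZZ~. \]
By naturality it takes $g_*b$ to $m\ind(X)$. By lemma~\ref{lem-wu},
\[ \langle s,w(g_*b)\rangle=m\langle u,w(a)\rangle=1\in\FF_2~. \]
So $g_*b$ is not divisible by $2$, and $m\ind(X)$ is an odd integer.

If $X$ has finite covering dimension, then $X^+$ has covering dimension $n$ by Alexandroff's theorem. Hopf's theorem then allows us to choose $P=S^n$ and $m=1$. \qed

\begin{rem}
For ENRs, Quinn's index \cite{Quinn} is congruent to $1$ mod $8$. We do not prove that congruence for general cohomology manifolds, and we do not need it.
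\end{rem}

If $\ind(X)\ne0$, the Poincar\'e dual of $\sL(X)/\ind(X)$ is a class in $\bigoplus_{j\ge0}H^{4j}(X;\QQ)$ with constant term $1$. It does not depend on the orientation. In the $j$-th Hirzebruch polynomial the coefficient of $p_j$ is nonzero. So this class is the total Hirzebruch polynomial of unique elements
\[ p_j(X)\in H^{4j}(X;\QQ)~, \]
which we call the \emph{Pontryagin classes} of $X$. For a disconnected space we work on each component.

\begin{thm}\label{thm-pont}
Rational Pontryagin classes are defined for all integral cohomology manifolds, and for all oriented rational cohomology manifolds of nonzero index. They are natural for open embeddings, and for a smooth manifold they are the classes of the tangent bundle.

Let $X$ be a connected oriented rational cohomology manifold. Let $g\co X\to X'$ be a proper map to a locally compact second countable Hausdorff space, such that each fiber has the rational \v Cech cohomology of a point. Then $X'$ is an oriented rational cohomology manifold, $g_*\sL(X)=\sL(X')$ and $\ind(X)=\ind(X')$. If the index is nonzero, then $g^*p_j(X')=p_j(X)$ for all $j$.
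\end{thm}

\proof In the oriented case, the first paragraph follows from theorem~\ref{thm-odd} and proposition~\ref{prop-L}. A nonorientable integral cohomology manifold has an orientation double cover. The Pontryagin classes of that cover are invariant under the deck transformation, so they descend uniquely.

For the second paragraph, proper base change gives $g_*\QQ_X=\QQ_{X'}$. So $X'$ has finite cohomological dimension, $\QQ_{X'}$ is tame, and the direct image of the form on $\QQ_X$ is an orientation of $X'$ with $g_*[X]=[X']$. (This much is Wilder's monotone mapping theorem.) Proposition~\ref{prop-L}(ii) gives $g_*\sL(X)=\sL(X')$. The rest follows because $g^*$ is a ring isomorphism compatible with Poincar\'e duality. \qed

\section{Actions of locally compact groups}\label{sec-padic}

Actions are jointly continuous. An action of a locally compact group on $X$ extends continuously to $X^+$. If $f$ is a probe and $\gamma$ is close to the identity, then $f\gamma$ is uniformly close to $f$, and so homotopic to it. Hence every class in $H^*_c(X)$ has an open stabilizer. We write $\ZZ_p$ for the $p$-adic integers. The decomposition by characters in the next proof follows \cite{OpenAI}.

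\begin{thm}\label{thm-padic}
If $\ZZ_p$ acts effectively on a connected oriented rational cohomology manifold $X$, then $\ind(X)=0$.
\end{thm}

\proof Let $n=\dim X$. After passing to an open subgroup, we may assume that $G\cong\ZZ_p$ acts effectively on $X$ and trivially on $H^n_c(X;\QQ)$. Let $\pi\co X\to Y=X/G$ be the orbit map. It is proper and has totally disconnected fibers. So $\pi_*\QQ_X$ is a sheaf in degree $0$, whose stalks are the locally constant functions on the orbits. Averaging over $G$ gives a retraction
\[ \av\co\pi_*\QQ_X\lra\QQ_Y~. \]
Thus $H^*_c(V;\QQ)$ is the invariant summand of $H^*_c(\pi^{-1}V;\QQ)$, naturally in the open set $V\subset Y$. This has three consequences. The space $Y$ has rational cohomological dimension at most $n$. The map $\pi^*\co H^n_c(Y;\QQ)\to H^n_c(X;\QQ)$ is an isomorphism. And for nonempty $V$ the map $H^n_c(V;\QQ)\to H^n_c(Y;\QQ)$ is onto, by example~\ref{expl-cm}.

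Regard $\CC_X$ as a sheaf of real vector spaces, with the form given by $\operatorname{Re}(a\bar b)$ and the orientation. It is the orthogonal sum of two copies of $\RR_X$. Put $F=\pi_*\CC_X$. A morphism from a sheaf $E$ to $\omega_Y[-n]$ is the same as a linear form on $H^n_c(Y;E)$, and $H^n_c$ of the kernel of $\av$ is zero. So the form on $F$ is the pairing
\[ F\otimes_\RR F\lra\RR_Y~,\qquad a\otimes b\mapsto\av\operatorname{Re}(a\bar b)~, \]
followed by a morphism $\RR_Y\to\omega_Y[-n]$. Over $\RR$, a form is determined by its underlying symmetric pairing.

Let $\hat G\cong\ZZ/p^\infty$ be the character group. For $\chi\in\hat G$ let $F_\chi\subset F$ consist of the functions with $a(\gamma x)=\chi(\gamma)a(x)$. A locally constant function on an orbit is invariant under an open subgroup, so $F=\bigoplus_\chi F_\chi$. The summands are mutually orthogonal. For any subset $S\subset\hat G$, the sheaf $F_S=\bigoplus_{\chi\in S}F_\chi$ is therefore an orthogonal summand of $F$, and hence self-dual. Fix $u\in H^n_c(Y;\QQ)$ with $\langle\pi^*u,[X]\rangle=1$, and put
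\[ \lambda(S)=\langle u,\sL_n(F_S)\rangle~. \]
By proposition~\ref{prop-L}, $\lambda$ is finitely additive, $\lambda(\hat G)=2\ind(X)$, and there is an integer $m>0$ with $m\lambda(S)\in\ZZ$ for all $S$.

Let $\chi$ have order $p^k$, where $k\ge1$. As the action is effective, some point $x$ is not fixed by $p^{k-1}G$. Its stabilizer then lies in $p^kG=\ker\chi$. The function $\gamma x\mapsto\chi(\gamma)$ on its orbit extends to a section $t$ of $F_\chi$ over an open neighborhood $V$ of $\pi(x)$. After shrinking $V$ we have $|t|=1$. Multiplication by $t$ is an isometry from $F_S|_V$ to $F_{\chi S}|_V$, for every $S$. Since $u$ comes from $H^n_c(V;\QQ)$, proposition~\ref{prop-L}(ii) gives $\lambda(\chi S)=\lambda(S)$.

Take $S$ to be a set of coset representatives for the subgroup generated by $\chi$. Then $\hat G$ is the disjoint union of the $p^k$ sets $\chi^iS$, and
\[ 2m\ind(X)=p^k\,m\lambda(S)\in p^k\ZZ~. \]
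This holds for all $k$, with $m$ fixed. Hence $\ind(X)=0$. \qed

\begin{thm}\label{thm-HS}
A locally compact Hausdorff group $G$ which acts effectively on a connected integral cohomology manifold $X$ is a Lie group.
\end{thm}

\proof We may assume $n=\dim X\ge1$. If $X$ is not orientable, the action lifts canonically to the orientation double cover. The lift is continuous. Indeed, for connected oriented open sets $V\Subset V'$, the argument with probes given above shows that all $\gamma$ near the identity map $V$ to $V'$ preserving the orientation. So we may assume that $X$ is oriented.

By the theorem of Gleason and Yamabe \cite{MZ}, it suffices to find a compact neighborhood of the identity which contains no nontrivial closed subgroup. A nontrivial compact group contains a nontrivial closed abelian subgroup. The character group of that subgroup maps onto some $\ZZ/p^k$ with $k\ge1$, or onto some $\ZZ/p^\infty$. So the group contains a subgroup of prime order or a copy of $\ZZ_p$. Copies of $\ZZ_p$ in $G$ are excluded by theorems~\ref{thm-odd} and~\ref{thm-padic}.

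Small subgroups of prime order are excluded by the theorem of Newman and Smith \cite{Smith}, whose proof we recall. Let $c$ generate $H^n_c(X;\ZZ)$, and write $c=f^*u$ for a probe $f\co X^+\to P$. Embed $P$ in a euclidean space, with a neighborhood retraction $r$. Suppose that a subgroup $C$ of prime order $p$ lies in a sufficiently small neighborhood of the identity, chosen in terms of $f$ and $r$ only. Then
\[ x\mapsto r\Big(\frac1p\sum_{\gamma\in C}f(\gamma x)\Big) \]
is a $C$-invariant probe homotopic to $f$. So $c$ is $C$-invariant and is pulled back from a class $c'\in H^n_c(X/C;\ZZ)$. The fixed set $Z$ of $C$ is not all of $X$, so $H^n_c(Z;\ZZ)=0$. Hence $c'$ comes from the open set $(X\smin Z)/C$. That set has cohomological dimension $n$, being locally homeomorphic to $X$. By Mayer--Vietoris, $c'$ is a sum of classes which come from evenly covered open sets. The pullback of each of these to $X$ has the form $\sum_{\gamma\in C}\gamma^*c''=pc''$. Thus $c$ is divisible by $p$, a contradiction. \qed

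\end{document}
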